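\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sp}{\mathbb S}
\newcommand{\E}{\mathbf E}
\newcommand{\ST}{\mathcal S_T}
\newcommand{\les}{\lesssim}
\newcommand{\less}{\lessapprox}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\avg}{Avg}

\begin{document}
\title{The sharp range of boundedness for uncentered spherical maximal functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to the endpoint, the exponents $p$ for which the uncentered spherical maximal function is bounded on $L^p(\R^n)$ when its translations range over a set of finite $s$-dimensional upper Minkowski content. The result holds for all $n\ge2$ and $0\le s<n-1$. It follows from sharp $L^p$-estimates for spherical averages relative to fractal measures, which in the plane give the diagonal case of a conjecture of Ham, Ko and Lee.
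\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge2$ and let $\sigma$ be the normalized surface measure on $\Sp^{n-1}$. Given a compact set $T\subset\R^n$, the \emph{uncentered spherical maximal operator} acts on continuous, compactly supported functions by
\[
\ST f(x)=\sup_{u\in T}\sup_{t>0}\Big|\int_{\Sp^{n-1}}f(x+t(u+y))\,d\sigma(y)\Big|.
\]
It was introduced by Chang, Dosidis and Kim \cite{CDK}. For $T=\{0\}$ it is the operator of Stein \cite{Stein} and Bourgain \cite{Bourgain}, which is bounded on $L^p$ exactly when $p>n/(n-1)$. For $T=\Sp^{n-1}$, Nikodym sets for spheres rule out every finite $p$. The intermediate cases are measured by the condition that $T$ has \emph{finite $s$-dimensional upper Minkowski content}:
\begin{equation}\label{eq:cover}
T\text{ can be covered by }O(\delta^{-s})\text{ balls of radius }\delta,\qquad 0<\delta<1/2.
\end{equation}
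We find the critical exponent under this condition for every $n$ and every $s<n-1$. (See Theorem~\ref{thm:main}.) We deduce it from a sharp estimate for spherical averages relative to fractal measures. (See Theorem~\ref{thm:avg}.)

\subsection{Uncentered spherical maximal functions}
For $0\le s<n-1$, define
\[
p(n,s)=1+\begin{cases}
\max\big(\frac1{n-1},\frac{1+s}{2n-3}\big),&0\le s\le1,\\[3pt]
\max\big(\frac2{2n-3},\frac s{2n-4}\big),&1\le s\le2,\\[3pt]
\max\big(\frac1{n-\lfloor s\rfloor},\frac{1+s-\lceil s\rceil}{n-\lceil s\rceil}\big),&s\ge2.
\end{cases}
\]
In particular, $p(2,s)=2+s$.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $0\le s<n-1$.
\begin{enumerate}[label=(\roman*)]
\item If $T$ is compact and satisfies \eqref{eq:cover}, then $\ST$ is bounded on $L^p(\R^n)$ for all $p>p(n,s)$.
\item If $p<p(n,s)$, there is such a set $T$ for which $\ST$ is unbounded on $L^p(\R^n)$.
\end{enumerate}
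\end{theorem}

Part (ii) comes from the examples in \cite[Section 5.4]{CDK}, which we recall in Section~\ref{sec:lower}. The new assertion is (i). The range obtained in \cite[Theorem 1.10]{CDK} is
\[
p>\begin{cases}
2+\min\big(1,\max(s,\frac{4s-2}{2-s})\big),&n=2,\\[2pt]
1+\big[n-1-s+\max(0,\min(1,\frac{2s-n+3}4))\big]^{-1},&n\ge3,
\end{cases}
\]
and we know of no later improvement. That range was known to be sharp for $s=0$, for $n=2$ and $s\le\sqrt3-1$, for $(n,s)=(3,1)$, and for integers $s\ge(n+1)/2$.

Two consequences of Theorem~\ref{thm:main} are worth noting.
\begin{enumerate}
\item If $s\le\frac{n-2}{n-1}$, then $\ST$ is bounded in the whole range $p>\frac n{n-1}$ of the centered operator.
\item The operator $\mathcal N_T$ of \cite{CDK}, in which $t=1$, is dominated by $\ST$. For some $(n,s)$ this improves its known range. For instance, $p>7/5$ becomes $p>4/3$ when $(n,s)=(5,5/2)$.
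\end{enumerate}

\subsection{Spherical averages relative to fractal measures}
Let $\avg f(x,t)$ be the average of $f$ over the sphere with center $x$ and radius $t$. Let $\mathcal C(\alpha)$ be the class of Borel measures $\nu$ on $\R^n\times[1,2]$ with $\nu(B_r)\le r^\alpha$ for all balls of radius $r\le1$.

\begin{theorem}\label{thm:avg}
Let $n\ge2$, $1<\alpha\le n$ and $p>p(n,n-\alpha)$. Then, uniformly in $\nu\in\mathcal C(\alpha)$,
\[
\|\avg f\|_{L^p(\nu)}\les\|f\|_{L^p(\R^n)}.
\]
\end{theorem}

For $n=2$ the condition reads $p>4-\alpha$. This is the diagonal case of \cite[Conjecture 1.2]{HKL} for $1<\alpha\le2$. Ham, Ko and Lee proved it for $\alpha\ge3-\sqrt3$. The range $p>3$ is due to \cite{CDK}, building on \cite{Wolff97,PYZ}. The remaining values of $\alpha$ are listed as open in \cite{PW}.

Theorem~\ref{thm:avg} rests on an estimate for the overlap of annuli. Write $\|\nu\|$ for the mass of $\nu$ and $[\nu]_\alpha=\sup r^{-\alpha}\nu(B_r)$, and put
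\[
F_\delta\nu(y)=\delta^{-1}\nu\{(x,t):\big||y-x|^2-t^2\big|\le\delta\}.
\]
The notation $A\less B$ means $A\le C_\eps\delta^{-\eps}B$ for every $\eps>0$. For $\beta\ge0$, let $\E(n,\alpha,q,\beta)$ denote the statement that
\begin{equation}\label{eq:E}
\int_{\R^n}(F_\delta\nu)^q\less\delta^{-\beta}\|\nu\|\,[\nu]_\alpha^{q-1},\qquad0<\delta<1,
\end{equation}
uniformly for measures $\nu$ supported on any given compact subset of $\R^n\times(0,\infty)$.

\begin{theorem}\label{thm:annuli}
Let $n\ge2$ and $1<\alpha\le n$, and let $q$ be the exponent conjugate to $p(n,n-\alpha)$. Then $\E(n,\alpha,q,0)$ holds. In addition, $\E(2,1,3/2,0)$ holds.
\end{theorem}

The last assertion is the theorem of Wolff \cite{Wolff97} in the form given by Pramanik, Yang and Zahl \cite{PYZ}. Our argument reproves it.

We sketch the proof of Theorem~\ref{thm:annuli}. For $n=2$ it becomes an incidence problem for light planks. We follow the dimensional constant of the measure as the angular scale decreases. Differentiating in the scale lets us assume that the directions through each point form a regular set. We then split a plank into a tube and a slab, and estimate the two separately.

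For $n\ge3$ we fix several of the spheres and study how the others cut their intersection. The induced measure has, on average, a larger dimension than the trivial bound predicts. We quantify this by an estimate for volumes of random simplices (Lemma~\ref{lem:simplex}). This leaves three model cases, one of which reduces to Wolff's theorem.

Several ingredients are borrowed. Uniform sets and branching functions are used as in \cite{OS} and, in phase space, \cite{CPZ}. The high--low method is from \cite{GSW}, and the pair counting goes back to Kaufman \cite{Kaufman}. Refined decoupling is combined with a self-improving plank bound in \cite{GGGHMW,Harris}, and with the high--low method for circles in \cite{Xie}. Lemma~\ref{lem:simplex} uses a multilinear identity of Drury's type \cite{Drury} and a bootstrap in the spirit of \cite{OSW}. For $l=1$ and measures on $\R^{j+1}$, it is essentially a projection estimate from \cite{DOV}.

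\begin{remark}
We do not decide the endpoint $p=p(n,s)$, the sharp range for $\mathcal N_T$, or the off-diagonal part of the conjecture in \cite{HKL}.
\end{remark}

\subsection*{Organization of the article}
Section~\ref{sec:reduce} derives Theorems~\ref{thm:main}(i) and \ref{thm:avg} from Theorem~\ref{thm:annuli}. The latter is proved in Section~\ref{sec:circles} for $n=2$ and in Section~\ref{sec:spheres} for $n\ge3$. Section~\ref{sec:lower} contains the lower bounds. Appendix~\ref{sec:app} contains geometric estimates for fractal measures.

\section{The maximal function $\ST$}\label{sec:reduce}

\subsection{Reductions using Littlewood--Paley theory}
Convolving $\nu$ with a $\delta$-ball shows that only radii $r\ge\delta$ matter in the definition of $[\nu]_\alpha$ in \eqref{eq:E}. The statement $\E(n,\alpha,q,\beta)$ remains true when $\alpha$ is increased. Since $\int F_\delta\nu\les\|\nu\|$, H\"older's inequality shows that $\E(n,\alpha,q,0)$ remains true when $q\ge1$ is decreased.

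For dyadic $\lambda\ge2$, let $\psi_\lambda$ be a radial Littlewood--Paley kernel at frequency $\sim\lambda$, and let $\psi_1$ be the remaining low frequency kernel. Put $A_\lambda f=\avg(f*\psi_\lambda)$ and
\[
A_\lambda^*\nu(y)=\int\psi_\lambda*\sigma_t(y-x)\,d\nu(x,t),
\]
where $\sigma_t$ is the dilate of $\sigma$ by $t$. For $t\sim1$ we have
\begin{equation}\label{eq:kernel}
|\psi_\lambda*\sigma_t(y)|\les_N\lambda(1+\lambda||y|-t|)^{-N}.
\end{equation}
Conversely, the normalized $\delta$-annulus is dominated by $\phi_\delta*\sigma_t$, where $\phi_\delta\ge0$ is an approximate identity with frequencies $O(1/\delta)$. Hence $\E(n,\alpha,q,\beta)$ is equivalent to
\begin{equation}\label{eq:Elambda}
\|A^*_\lambda\nu\|_q^q\less\lambda^\beta\|\nu\|[\nu]_\alpha^{q-1}\qquad(\delta=1/\lambda).
\end{equation}

We use two known estimates. Both are recalled in \cite[Section 4.3]{CDK}, and the passage from the wave equation to averages is in \cite[Section 4.4]{CDK}.

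\begin{theorem}[{\cite[Theorem 3.1]{CHL}}, see also \cite{Erdogan}]\label{thm:CHL}
Let $n\ge3$, $1<\alpha\le n$ and $\kappa_n(\alpha)=\min(\alpha-1,\frac{n+2\alpha-5}4)$. If $\nu$ is supported on a fixed compact subset of $\R^n\times(0,\infty)$ and $[\nu]_\alpha\le1$, then
\[
\lambda^{1-n}\int_{|\xi|\sim\lambda}|\widehat{g\nu}(\xi,\pm|\xi|)|^2d\xi+\|A_\lambda^*(g\nu)\|_2^2\less\lambda^{-\kappa_n(\alpha)}\|g\|_{L^2(\nu)}^2.
\]
\end{theorem}

Note that $\kappa_3(\alpha)=(\alpha-1)/2$, and that $\kappa_n(\alpha)=\alpha-1$ when $n\ge4$ and $\alpha\le3/2$.

\begin{theorem}[{\cite[Theorem 1.5]{HKL}}]\label{thm:HKL}
Let $n=2$, $1<\alpha\le2$ and $\nu\in\mathcal C(\alpha)$. Then $\|A_\lambda f\|_{L^4(\nu)}\les\lambda^{-c}\|f\|_4$ for some $c=c(\alpha)>0$.
\end{theorem}

\subsection{Proofs of Theorems \ref{thm:avg} and \ref{thm:main}(i)}

\begin{proof}[Proof that Theorem~\ref{thm:annuli} implies Theorem~\ref{thm:avg}]
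Let $\nu\in\mathcal C(\alpha)$. By \eqref{eq:kernel}, estimates for the restrictions of $\nu$ to unit cubes can be summed. So \eqref{eq:Elambda}, applied to $1_X\nu$, shows that $g\mapsto A_\lambda^*(g\nu)$ has restricted type $(q,q)$ with norm $\less1$.

This operator has strong type $(q_1,q_1)$ with norm $\les\lambda^{-c}$ for some $q_1<q$. We take $q_1=2$ if $n\ge3$, by Theorem~\ref{thm:CHL}, and $q_1=4/3$ if $n=2$, by Theorem~\ref{thm:HKL}. It also has strong type $(1,1)$ with norm $O(1)$. Interpolation and duality give
\begin{equation}\label{eq:decay}
\|A_\lambda f\|_{L^p(\nu)}\les\lambda^{-c(p)}\|f\|_p,\qquad p(n,n-\alpha)<p<\infty,
\end{equation}
with $c(p)>0$. Now sum in $\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $p(n,s)<p<\infty$. Let $P_k$ be the Littlewood--Paley operator at frequency $2^k$, and set
\[
M_{j,l}f(x)=\sup_{u\in T}\sup_{1\le t\le2}|\avg(P_{j-l}f)(x+2^ltu,2^lt)|,\qquad j\ge1,\ l\in\Z.
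\]
We linearize as in \cite{CDK}. Given measurable $t(x)\in[1,2]$ and $u(x)\in T$, let $\nu$ be the image of Lebesgue measure under $x\mapsto(x+t(x)u(x),t(x))$. The preimage of $B((x_0,t_0),r)$ lies within $O(r)$ of $x_0-t_0T$, so $\nu(B_r)\les r^{n-s}$. By \eqref{eq:decay} and scaling, $\|M_{j,l}\|_{p\to p}\les2^{-cj}$. The frequencies $\les2^{-l}$ contribute at most a multiple of the Hardy--Littlewood maximal function.

If $p\ge2$, then $\|\sup_lM_{j,l}f\|_p^p\les2^{-cjp}\sum_l\sum_{|k-l|\le2}\|P_kf\|_p^p\les2^{-cjp}\|f\|_p^p$, and we sum in $j$.

If $p<2$, we use the bootstrap of \cite{NSW}. Let $B_L$ be the norm of $\ST$ with $t$ restricted to $[2^{-L},2^L]$. It is finite by the bounds above. The operator $(f_l)\mapsto(M_{j,l}f_l)_{-L\le l<L}$ has norm $\les2^{-cj}$ on $L^p(\ell^p)$. By positivity and the Hardy--Littlewood theorem, it has norm $\les B_L$ on $L^p(\ell^\infty)$. So it has norm $\les2^{-cjp/2}B_L^{1-p/2}$ on $L^p(\ell^2)$. The Littlewood--Paley inequality now gives $B_L\les1+B_L^{1-p/2}$, and hence $B_L\les1$.
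\end{proof}

\section{Circles}\label{sec:circles}

In this section $0\le\theta\le1$, $\alpha=1+\theta$ and $\gamma=1/(2-\theta)$. We prove $\E(2,\alpha,1+\gamma,0)$, which is Theorem~\ref{thm:annuli} for $n=2$.

\subsection{Reduction to planks}
Identify $z\in\R^3$ with the polynomial $z(x)=z_0+z_1x+z_2x^2$. A \emph{$\delta$-plank} with direction $x\in\delta\Z\cap[0,1]$ is a set
\[
\{z:|z(x)-a|\le\delta^2,\ |z'(x)-b|\le\delta,\ |z_2|\le1\},\qquad a\in\delta^2\Z,\ b\in\delta\Z.
\]
In this section $T$ denotes a $\delta$-plank, and sums over $T$ run over all of them.

\begin{proposition}\label{prop:plank}
If $\nu$ is supported on the unit ball of $\R^3$, then
\[
\sum_T\nu(T)^{1+\gamma}\less\delta^{\theta\gamma}\|\nu\|[\nu]_\alpha^\gamma.
\]
\end{proposition}

\begin{proof}[Proof that Proposition~\ref{prop:plank} implies $\E(2,\alpha,1+\gamma,0)$]
Let $q=1+\gamma\le2$ and $\delta=\lambda^{-1/2}$. Split $A_\lambda^*\nu=\sum_eg_e$ smoothly into frequency sectors of angle $\delta$ about directions $e\in\Sp^1$. Interpolation between $L^1$ and $L^2$ gives $\|A_\lambda^*\nu\|_q^q\les\sum_e\|g_e\|_q^q$. By stationary phase,
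\[
|g_e(y)|\les\lambda\sum_\pm\int\big(1+\lambda|(x-y)\cdot e\pm t|+\lambda^{1/2}|(x-y)\cdot e^\perp|\big)^{-N}d\nu(x,t).
\]
By symmetry, it is enough to treat the sign $+$ and $e=(1-v^2,2v)/(1+v^2)$ with $0\le v\le1$. Put
\[
z(v)=(1+v^2)(x\cdot e+t)=(t+x_1)+2x_2v+(t-x_1)v^2.
\]
Then $z'(v)=2v(x\cdot e+t)+2x\cdot e^\perp$. So in the linear coordinates $z$, the weight above is adapted to a $\delta$-plank with direction $v$. It is essentially constant for $y$ in rectangles of area $\lambda^{-3/2}$. After a fixed dilation we obtain
\[
\|A_\lambda^*\nu\|_q^q\less\lambda^{q-3/2}\delta^{\theta\gamma}\|\nu\|[\nu]_\alpha^\gamma.
\]
Since $q-3/2=\theta\gamma/2$, this is \eqref{eq:Elambda}.
\end{proof}

\subsection{Two-dimensional measures}
For a direction $x$, let $(\xi_0,\xi_1,\xi_2)$ be the frequency coordinates dual to $(z(x),z'(x),z_2)$. For a fixed frequency, $\xi_0$ does not depend on $x$, while $\partial_x\xi_1=-\xi_0$ and $\partial_x\xi_2=-2\xi_1$. We use refined decoupling for the cone, a consequence of \cite{BD}, in the following form.

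\begin{theorem}[\cite{GGGHMW}, see also the appendix of \cite{Harris}]\label{thm:RD}
Let $\mathbb W$ be a set of $\delta$-planks. For $T\in\mathbb W$, let $f_T$ be bounded by $1$, decay rapidly away from $T$, and have frequencies $|\xi_0|\sim\delta^{-2}$, $|\xi_1|\les\delta^{-1}$, $|\xi_2|\les1$ in the coordinates of $T$. If each point of $Y\subset B(0,1)$ lies in at most $M\ge1$ of the dilates $\delta^{-\eps}T$, then
\[
\int_Y\Big|\sum_{T\in\mathbb W}f_T\Big|^6\les_\eps\delta^{-O(\eps)}M^2\delta^3\,\#\mathbb W.
\]
\end{theorem}

\begin{lemma}\label{lem:two}
If $\nu$ is supported on the unit ball and $\nu(B_r)\le Kr^2$ for $r\ge\delta^2$, then $\sum_T\nu(T)^{3/2}\less(\delta K)^{1/2}\|\nu\|$.
\end{lemma}

\begin{proof}
Let $S(\delta)$ be the least constant such that
\[
\Big\|\sum c_T1_T\Big\|_{L^3(\nu)}^3\le S(\delta)\,\delta\sum c_T^3
\]
for all $c_T\ge0$ and all such $\nu$ with $K=1$. By duality it suffices to show that $\tau=\limsup_{\delta\to0}\log S(\delta)/\log(1/\delta)$ is at most $0$. Clearly $\tau<\infty$. Suppose $\tau>0$, fix a small $\eps>0$, and let $a=2-\eps$.

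Majorize $1_T$ by a bump function $\phi_T\ge0$ with frequencies $|\xi_0|\les\delta^{-2}$, $|\xi_1|\les\delta^{-1}$, $|\xi_2|\les1$. Decompose smoothly
\[
\phi_T=\phi_T^{\rm hi}+\sum_b\phi_T^b.
\]
Here $|\xi_0|\gtrsim\delta^{-a}$ for $\phi_T^{\rm hi}$. For $\phi^b_T$ we have $|\xi_0|\les\delta^{-a}$ and $|\xi_1|\sim\delta^{-b}$, where $a/2\le b\le1$ takes $O(\log\delta^{-1})$ values. When $b=a/2$ we require only $|\xi_1|\les\delta^{-b}$.

\emph{The terms $\phi_T^b$.} Let $v=a-b\le1-\eps/2$ and $c=b-v\ge0$. Let $f_x$ be the sum of $c_T\phi_T^b$ over planks with direction $x$, so that $\sum_x\|f_x\|_3^3\les\delta^3\sum c_T^3$. Group the directions into intervals $I$ of length $\delta^v$, and put $f_I=\sum_{x\in I}f_x$.

Each $I$ contains $O(\delta^{v-1})$ directions. A given frequency occurs for $O(\delta^{b-1})$ of them. Indeed, if $b>a/2$, then $|\xi_2|\les1$ and $|\partial_x\xi_2|\sim\delta^{-b}$ confine $x$ to two intervals of length $O(\delta^b)$. If $b=a/2$, then $v=b$. Interpolation between $L^2$ and $L^\infty$ gives
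\[
\sum_I\|f_I\|_3^3\les\delta^{b+v-2}\sum_x\|f_x\|_3^3\les\delta^{a+1}\sum c_T^3.
\]
In the coordinates of any $x\in I$, the frequencies of $f_I$ lie in a box of size $O(\delta^{-a})\times O(\delta^{-b})\times O(\delta^{-c})$. Tile $\R^3$ by dual boxes $Q$ and let $d_Q=\sup_Q|f_I|$. Summing over $I$ and $Q$, we get
\[
\sum d_Q^3\les\delta^{-a-b-c}\sum_I\|f_I\|_3^3\les\delta^{1-b-c}\sum c_T^3.
\]
Dilating a ball of radius $\delta^c$ to the unit ball turns the boxes $Q$ into $\delta^v$-planks, and the constant of $\nu$ becomes $\delta^{2c}$. Summing over such balls,
\[
\Big\|\sum c_T\phi_T^b\Big\|_{L^3(\nu)}^3\les\delta^{2c}S(\delta^v)\delta^v\sum d_Q^3\les S(\delta^v)\,\delta\sum c_T^3.
\]

\emph{The term $\phi_T^{\rm hi}$.} At a logarithmic cost, assume $c_T\sim1$ for $N$ planks and $c_T=0$ for the rest. Let $H=\sum c_T\phi_T^{\rm hi}$. Let $M(z)$ count those of the $N$ planks whose dilates $\delta^{-C\eps}T$ contain $z$. The set where $M=0$ is negligible. For dyadic $M_0\ge1$ let $Y=\{M\sim M_0\}$. The definition of $S$, applied to $\delta^{-O(\eps)}$ translates of the planks, gives
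\[
M_0^3\,\nu(Y)\les\delta^{-O(\eps)}S(\delta)\delta N.
\]

Consider the part of $\phi_T^{\rm hi}$ with $|\xi_0|\sim\delta^{-2}/L$, where $L\les\delta^{-\eps}$. A dilation by $L$ turns it into a sum of $\delta^{-O(\eps)}$ wave packets on $L\delta$-planks, and each such plank is used $\delta^{-O(\eps)}$ times. So Theorem~\ref{thm:RD} applies on the $\delta^{2-\eps}$-neighborhood of $Y$, with a loss $\delta^{-O(\eps)}$. Also, $H$ has frequencies $O(\delta^{-2})$, and $\nu$ has density $O(\delta^{-2})$ at scale $\delta^2$. Thus $\int_Y|H|^6d\nu\les\delta^{-O(\eps)}M_0^2\delta N$. By Cauchy--Schwarz,
\[
\int_Y|H|^3d\nu\les\delta^{-O(\eps)}\big(M_0^2\nu(Y)\,\delta N\big)^{1/2}\les\delta^{-O(\eps)}S(\delta)^{1/2}\delta N.
\]

We conclude that $\tau\le\max((1-\eps/2)\tau,\ \tau/2+O(\eps))$, which is false for small $\eps$.
\end{proof}

\subsection{Profiles}
For the rest of this section, $\delta\to0$ along a sequence and we pass to subsequences freely. We write $A\approx B$ for $A=\delta^{o(1)}B$.

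A \emph{configuration} is a uniformly bounded sequence of nonempty finite sets $\Omega\subset\R^3\times\R$ with $\#\Omega\le\delta^{-O(1)}$. Let $Z$ be the projection of $\Omega$ to $\R^3$, and let $\Omega_z$ be the fiber over $z$. A \emph{type} is a quadruple $(u;a,b,c)$ with
\[
0\le c\le b\le a\le2,\qquad\max(a-b,b-c)\le u\le1.
\]
The \emph{cell} of this type around $(z,x)\in\Omega$ consists of all $(z+p,\tilde x)\in\Omega$ with
\[
|\tilde x-x|\le\delta^u,\qquad|p(x)|\le\delta^a,\qquad|p'(x)|\le\delta^b,\qquad|p''|\le\delta^c.
\]
By Taylor's formula, moving $x$ by $\delta^u$ changes these conditions only by constant factors. Up to such factors, the cells of one type partition $\Omega$.

We call $\Omega$ \emph{uniform}, with \emph{profile} $(D,G)$, if the following hold uniformly in $(z,x)\in\Omega$ and in the type:
\begin{gather*}
\#\Omega_z\approx\#\Omega/\#Z,\qquad\#\{\tilde x\in\Omega_z:|\tilde x-x|\le\delta^u\}\approx\delta^{D(u)}\#\Omega_z,\\
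\#(\text{cell})\approx\delta^{D(u)+G(u;a,b,c)}\#\Omega.
\end{gather*}
Then $\Omega_z$ meets $\approx\delta^{-D(u)}$ intervals of length $\delta^u$, and a proportion $\approx\delta^{G(u;a,b,c)}$ of $Z$ occurs in each cell. Enlarging cells by constant factors does not affect these counts. The functions $D$ and $G$ are nondecreasing in each variable and Lipschitz with an absolute constant. Moreover $D(0)=0$ and $0\le D'\le1$.

Every configuration has a uniform subset $\Omega'$ with $\#\Omega'\approx\Omega$ in cardinality. This is the usual pigeonholing. Given $N$ partitions, fix the dyadic sizes of the $N$ parts containing a point. This keeps a proportion $\eta\gtrsim(\log\delta^{-1})^{-N}$ of the points. Then repeatedly delete any part that retains less than $\eta/(2N)$ of its original size. Apply this to a grid of parameters whose mesh tends to $0$ slowly, and use the Arzel\`a--Ascoli theorem.

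If $\Omega$ is already uniform, then $\Omega'$ has the same profile, since neither the size nor the number of cells can increase. We make this refinement after each of the following operations.

\emph{Restriction.} Take a cell of type $(v_0;c_0+2v_0,c_0+v_0,c_0)$ around $(z,x)$. Rescale directions by $\delta^{-v_0}$ about $x$, replace $p$ by $\delta^{-c_0-2v_0}p(x+\delta^{v_0}\,\cdot)$, and replace $\delta$ by $\delta^\ell$. Here $\ell>0$ and $c_0+2v_0+2\ell\le2$. The new profile is
\begin{equation}\label{eq:window}
\frac{D(v_0+\ell u)-D(v_0)}\ell,\qquad\frac{G(v_0+\ell u;\,c_0+2v_0+\ell a,\,c_0+v_0+\ell b,\,c_0+\ell c)}\ell-\text{const}.
\end{equation}

\emph{Coarsening.} For $0\le t\le1$, round $z$ and $x$ to grids of mesh $\delta^t$ and discard repetitions. The points of the new set correspond to cells of type $(t;t,t,t)$. For $u,a\le t$ the new profile is therefore
\begin{equation}\label{eq:coarse}
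(D+J,\ G-J),\qquad J(u)=G(u;t,t,t)-G(0;t,t,t).
\end{equation}
Note that $J$ is nondecreasing and $J(0)=0$.

We write $P(v,c)=G(v;c+2v,c+v,c)$ for the exponent of planks, and $f(c)=P(0,c)$ for that of balls.

\begin{lemma}\label{lem:profile}
Every profile satisfies the following, where $0\le t\le1$.
\begin{enumerate}[label=(\alph*)]
\item $P(v,c)\ge2c+v+2D(v)+\min_{c\le c'\le c+2v}(f(c')-2c')$.
\item If $(u;a,b,c)$ is a type with $b-c=u$, and $0\le h\le\min(1-u,a-b)$, then
\[
G(u+h;a,b+h,c)\ge\min_{0\le g\le h}\big[G(u;a,b+g,c+g)+h-2g+D(u+g)-D(u)\big].
\]
\item $G(1;2,1,t)\ge\min\big[P(v,c)+D(2-c-v)-D(v)\big]$, where the minimum is over $t\le c\le2$ and $\max(0,1-c)\le v\le1-c/2$.
\item $P(1,0)\ge G(1;2,1,t)+G(t;t,t,0)-G(t;t,t,t)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Give each point of $Z$ mass $1/\#Z$.

(a) Restrict this measure to a ball of radius $O(\delta^c)$ about a point of $Z$, and dilate. At scales above $\delta^{2v}$, the resulting measure $\mu$ has two-dimensional constant $K\less\delta^{2c+\min(f(c')-2c')}$. A proportion $\approx1$ of its points each lie in $\gtrapprox\delta^{-D(v)}$ of the $\delta^v$-planks of mass $\gtrapprox\delta^{P(v,c)}$. Lemma~\ref{lem:two} gives $\delta^{-D(v)+P(v,c)/2}\less(\delta^vK)^{1/2}$, which is (a).

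(b) Fix a cell of type $(u;a,b,c)$ around $(z_0,x_0)$. Map the points $z_0+p$ that occur in a constant enlargement of it to $(\delta^{-b}p'(x_0),\delta^{-c}p'')\in\R^2$. The image measure $\mu$ has bounded support, and
\[
\|\mu\|\approx\delta^{G(u;a,b,c)},\qquad\mu(B_{\delta^g})\less\delta^{G(u;a,b+g,c+g)}.
\]
A pair $(z,x)$ in the cell determines the line through the image of $z$ with normal $(1,\delta^{-u}(x-x_0))$. In the notation of Lemma~\ref{lem:HL}, this line satisfies
\[
M_{\delta^h}\gtrapprox\rho:=\delta^{G(u+h;a,b+h,c)-h}.
\]

Fix $\eta>0$ and a large $K=K(\eta)$. For each pair choose a dyadic $r\in[\delta^h,1]$ maximizing $r^\eta M_r$, so that $M_r\gtrapprox\delta^\eta\rho$. A proportion $\approx1$ of the pairs choose the same $r\approx\delta^g$. If $r>1/K$, then $\delta^\eta\rho\less\|\mu\|$, which is the term $g=0$ in (b).

Otherwise $M_r\ge K^\eta M_{Kr}$ at the chosen lines. If $K$ is large, their $r$-neighborhoods in the space of lines lie in the set $\mathcal D$ where $M_r\ge C_0M_{Kr}$ and $M_r\gtrapprox\delta^\eta\rho$. A proportion $\approx1$ of the points have $\gtrapprox\delta^{D(u)-D(u+g)}$ chosen lines through them with $r$-separated directions. Hence, by Lemma~\ref{lem:HL},
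\[
\|\mu\|\,r\,\delta^{D(u)-D(u+g)}\less\int_{\mathcal D}M_r\less\frac1{\delta^\eta\rho}\int_{\mathcal D}M_r^2\less\frac{\|\mu\|\,\delta^{G(u;a,b+g,c+g)}}{\delta^\eta\rho\,r}.
\]
Letting $\eta\to0$ proves (b).

(c) Fix $z\in Z$. Count the pairs $(x,p)$ such that $x\in\Omega_z$ and $z+p$ occurs in the cell of type $(1;2,1,t)$ around $(z,x)$. There are $\approx\delta^{G(1;2,1,t)}\#Z\,\#\Omega_z$ of them. Sort them dyadically according to
\[
\max(|p|,\delta^2)\sim\delta^c,\qquad\max(|p'(x)|,\delta^{1+c/2})\sim\delta^{c+v}.
\]
Then $(c,v)$ lies in the stated range, and $z+p$ occurs in the enlarged cell of type $(v;c+2v,c+v,c)$ around $(z,x)$. As $x$ varies there are $\approx\delta^{-D(v)}$ such cells. This leaves $\less\delta^{P(v,c)-D(v)}\#Z$ choices of $p$.

Given $p$, the point $x$ lies in $O(1)$ intervals of length $\delta^{2-c-v}$. If $|p'(x)|\sim\delta^{c+v}$, this follows from $|p(x)|\le\delta^2$. If $|p'(x)|\les\delta^{1+c/2}$ and $\delta^c\gg\delta^2$, it follows from $|p''|\sim\delta^c$. If $\delta^c\sim\delta^2$, it is trivial. So there are $\less\delta^{D(2-c-v)}\#\Omega_z$ choices of $x$, and (c) follows.

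(d) A cell of type $(1;2,1,0)$ lies in $O(1)$ cells of type $(t;t,t,0)$. These are covered by $\approx\delta^{G(t;t,t,0)-G(t;t,t,t)}$ cells of type $(t;t,t,t)$. Each of the latter meets the original cell in $O(1)$ cells of type $(1;2,1,t)$.
\end{proof}

The next lemma estimates tubes when the directions have a definite dimension at all scales.

\begin{lemma}\label{lem:tube}
Let $0\le\kappa\le1$ and $0<e<1$. Suppose that $D(u')-D(u)\ge\kappa(u'-u)-e$ whenever $u\le u'$. Then for $0\le t\le1$,
\[
G(t;t,t,0)\ge G(t;t,t,t)-f(t)+\min_{c\le t}(f(c)-2c)+(1+\kappa)t-O(\sqrt e).
\]
\end{lemma}

\begin{proof}
Let $m=\min_{c\le t}(f(c)-2c)$. By \eqref{eq:coarse}, coarsening preserves both $f$ and the hypothesis on $[0,t]$. So it suffices to prove $G(t;t,t,0)\ge m+(1+\kappa)t-O(\sqrt e)$, using the hypothesis only on $[0,t]$.

For $0\le c\le b\le t$ with $v:=t-b\le u:=b-c$, put
\[
H(b,c)=G(u;t,b,c)-2c-\kappa v-(1+\kappa)u.
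\]
Let $h=\sqrt e$. If $u=v$, then $H\ge m-2e$ by Lemma~\ref{lem:profile}(a). Since $G$ is Lipschitz, $H\ge m-O(h)$ whenever $u-v\le2h$. If $u-v>2h$, apply Lemma~\ref{lem:profile}(b) to the type $(u-h;t,b-h,c)$. It gives
\[
H(b,c)\ge\min_{0\le g\le h}H(b-h+g,c+g)-e.
\]
The new arguments are in the domain of $H$, and $u$ has decreased by $h$. Starting from $(b,c)=(t,0)$, we reach $u-v\le2h$ in at most $1/h$ steps. Hence $H(t,0)\ge m-O(h)-e/h$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:plank}}
For a profile, define the Lipschitz function
\[
\Phi(v)=\min_{0\le c\le2-2v}\big(P(v,c)-\alpha c\big),\qquad0\le v\le1.
\]

\begin{lemma}\label{lem:ode}
For almost every $v$, we have $\Phi'(v)\ge\theta+(2-\theta)D'(v)$.
\end{lemma}

\begin{proof}
Suppose $\Phi$ and $D$ are differentiable at $v_0\in(0,1)$, with derivatives $\varphi$ and $\kappa$. For small $\ell>0$, let $c_0$ attain the minimum defining $\Phi(v_0+\ell)$, and pass to the profile \eqref{eq:window}. Lemmas~\ref{lem:profile} and \ref{lem:tube} are unaffected by adding a constant to $G$. So we may take the constant in \eqref{eq:window} to be $(\Phi(v_0)+\alpha c_0)/\ell$. The new functions then satisfy, uniformly as $\ell\to0$,
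\[
D(u)=\kappa u+o(1),\qquad P(v,c)\ge\alpha c+\varphi v-o(1),\qquad P(1,0)=\varphi+o(1).
\]

Let $t\in[0,1]$ minimize $f(c)-2c$ on $[0,1]$. We have $P(1,0)\ge G(1;1,1,0)$ and $G(1;1,1,1)\ge f(1)$. So Lemma~\ref{lem:tube} at the scale $1$ gives
\begin{equation}\label{eq:first}
\varphi\ge f(t)-2t+1+\kappa-o(1)\ge1+\kappa-(1-\theta)t-o(1).
\end{equation}
At the scale $t$, the same lemma gives $G(t;t,t,0)-G(t;t,t,t)\ge-(1-\kappa)t-o(1)$. By Lemma~\ref{lem:profile}(c) and (d),
\begin{equation}\label{eq:second}
\varphi\ge-(1-\kappa)t+\min_{\substack{t\le c\le2\\0\le v\le1-c/2}}\big[\alpha c+\varphi v+\kappa(2-c-2v)\big]-o(1).
\end{equation}

Suppose $\varphi<2\kappa$. Then the minimum is attained at $c=t$, $v=1-t/2$, and \eqref{eq:second} becomes $(\theta+\kappa-\varphi/2)t\le o(1)$. Thus $t=o(1)$, and \eqref{eq:first} gives $\varphi\ge1+\kappa\ge2\kappa$, a contradiction.

So $\varphi\ge2\kappa$. The minimum is then attained at $c=t$, $v=0$, which gives
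\[
\varphi\ge2\kappa+\theta t-o(1).
\]
Multiply this by $1-\theta$ and add $\theta$ times \eqref{eq:first}. The terms containing $t$ cancel, and we obtain $\varphi\ge\theta+(2-\theta)\kappa$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:plank}]
Suppose the estimate fails by a fixed power of $\delta$ along a sequence. Move the mass to a $\delta^2$-grid and pigeonhole. We may then assume that $\nu$ is a multiple of counting measure on a finite set, with $\nu(B_r)\les r^\alpha$ for $r\ge\delta^2$. We may also assume that the sum is dominated by planks of mass $\sim m$.

Let $\Omega$ consist of the pairs $(z,x)$ such that $z$ lies in one of these planks with direction $x$. Pass to a uniform subset of size $\approx\#\Omega$. The planks still contain, on average, a proportion $\approx1$ of their original pairs. Therefore
\[
\sum_T\nu(T)^{1+\gamma}\approx m^\gamma\,\nu(Z)\,\delta^{-D(1)},\qquad m\less\nu(Z)\delta^{P(1,0)}.
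\]
The ball condition gives $\nu(Z)\delta^{\Phi(0)}\less1$. Integrating Lemma~\ref{lem:ode},
\[
P(1,0)=\Phi(1)\ge\Phi(0)+\theta+D(1)/\gamma.
\]
Hence $m^\gamma\less\delta^{\theta\gamma+D(1)}$, and the sum is $\less\delta^{\theta\gamma}\|\nu\|$. This is a contradiction.
\end{proof}

\section{Spheres in dimensions $n\ge3$}\label{sec:spheres}

We identify the sphere $(x,t)$ with the point $\zeta=(x,|x|^2-t^2)\in\R^{n+1}$. This map is bi-Lipschitz on compact subsets of $\R^n\times(0,\infty)$. Its advantage is that
\[
Q_\zeta(y)=|y-x|^2-t^2=|y|^2-2x\cdot y+\zeta_{n+1}
\]
is affine in $\zeta$. Affine spans of spheres are taken in these coordinates.

\subsection{Geometric estimates}
The three lemmas in this subsection are proved in Appendix~\ref{sec:app}. In each of them $\nu$ is supported on a fixed bounded set.

For a tuple $Z=(\zeta_0,\dots,\zeta_i)$, let $d_1\ge\dots\ge d_i$ be the singular values of the matrix with rows $\zeta_k-\zeta_0$. Put $V_a(Z)=\prod_k(d_k+a)$ and $V=V_0$. Thus $V(Z)$ is a constant multiple of the volume of the simplex $Z$, and $d_i$ is comparable to its least height. For a single point $V=1$. We write $N_r(E)$ for the $r$-neighborhood of $E$.

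\begin{lemma}[Simplices]\label{lem:simplex}
Let $j,l\ge1$ be integers, $0<\theta\le\frac1{j+1}$, and $\omega=l-1+(j+1)\theta$. Let $\nu$ be a measure on $\R^d$ with $[\nu]_{j+l-1+\theta}\le1$. Then
\begin{equation}\label{eq:simplex1}
\int V_\delta^{-l}\,d\nu^{j+2}\less\delta^{\omega-l}\|\nu\|.
\end{equation}
Moreover, if $0\le\omega_0<\omega$ and $\delta\le r\les1$, then
\begin{equation}\label{eq:simplex2}
\int V(Z)^{-\omega_0}\,\nu(N_r(\aff Z))\,d\nu^{j+1}(Z)\less r^\omega\|\nu\|.
\end{equation}
\end{lemma}

For two spheres $(x,t)$ and $(x',t')$, let $d$ be their distance as points and let $\Delta=\big||x-x'|-|t-t'|\big|$.

\begin{lemma}[Tangent pairs]\label{lem:tangent}
Let $n\in\{2,3\}$, $1<\alpha\le3$, $[\nu]_\alpha\le1$ and $0\le b<(\alpha-1)/2$. Then
\[
\iint d^{-1}(\Delta/d)^{-b}\,d\nu\,d\nu\les\|\nu\|.
\]
\end{lemma}

\begin{lemma}[Rich lines]\label{lem:lines}
Let $0<\theta<1$, and let $\nu$ be a measure on $\R^4$ with $[\nu]_{1+\theta}\le1$. For $w=|\zeta_0-\zeta_1|$ and a fixed constant $C$, put
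\[
\Lambda(\zeta_0,\zeta_1)=\sup_{r\ge\delta}r^{-1}\nu\big(N_r(\aff(\zeta_0,\zeta_1))\cap B(\zeta_1,Cw)\big).
\]
Then $\iint w^{-1}\Lambda^{\theta/(1-\theta)}\,d\nu\,d\nu\less\|\nu\|$.
\end{lemma}

\subsection{Lowering the dimension}
Throughout this subsection we assume that $\E(m,\alpha',q',\beta)$ holds for some $m\ge2$ and $q'>1$. Put
\[
\Gamma=m-2-(2-\alpha')(q'-1)+2\beta.
\]
We first extend the assumption to subspheres of $\Sp^m$ of all sizes. To $L=(e,\tau)\in\Sp^m\times[-2,2]$ we associate the function $L(u)=e\cdot u-\tau$.

\begin{lemma}\label{lem:radii}
For a finite measure $\mu$ on $\Sp^m\times[-2,2]$, let
\[
\varrho(L)=\max(|1-\tau^2|,\delta)^{1/2},\qquad K_\mu(L)=\sup_{a\ge\delta}a^{-\alpha'}\mu(B(L,a)).
\]
Then
\[
\int_{\Sp^m}\big(\delta^{-1}\mu\{|L(u)|\le\delta\}\big)^{q'}du\less\delta^{-\beta}\int\varrho^\Gamma K_\mu^{q'-1}\,d\mu.
\]
\end{lemma}

\begin{proof}
We may assume $0\le\tau\le1+\delta$. The functions $\varrho$ and $K_\mu$ take $O(\log\delta^{-1})$ dyadic values, so we may also assume that they are comparable to constants $\varrho$ and $K$. Split $\mu$ according to the cap of radius $\varrho/10$ that contains $e$. The corresponding functions of $u$ have boundedly overlapping supports. So it suffices to treat one cap, centered at the north pole.

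If $\varrho^2\les\delta$, then $\|\mu\|\les K\varrho^{\alpha'}$ and the integrand is supported on a set of measure $O(\varrho^m)$. The bound follows at once.

Otherwise, substitute $u=(2y,1-|y|^2)/(1+|y|^2)$ and write $e=(e',e_{m+1})$. Then
\[
(1+|y|^2)L(u)=-(\tau+e_{m+1})(|y-x|^2-t^2),\qquad x=\frac{e'}{\tau+e_{m+1}},\quad t=\frac{\sqrt{1-\tau^2}}{\tau+e_{m+1}}.
\]
Here $\tau+e_{m+1}\sim1$, $|x|\les\varrho$ and $t\sim\varrho$, and $L$ is a Lipschitz function of $(x,t)$. Dilate by $1/\varrho$. The thickness becomes $\delta/\varrho^2$, and the $\alpha'$-dimensional constant above that scale is $O(K\varrho^{\alpha'})$. By \eqref{eq:E} the integral is
\[
\less\varrho^{m-2q'}(\delta/\varrho^2)^{-\beta}\|\mu\|(K\varrho^{\alpha'})^{q'-1}=\delta^{-\beta}\varrho^\Gamma K^{q'-1}\|\mu\|.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:slice}
Let $n=m+j$ with $j\ge1$. Assume $\alpha>1$ if $j=1$, and $\alpha\ge j+1$ if $j\ge2$. Let $\nu$ be a measure on a compact set of spheres in $\R^n$ with $[\nu]_\alpha\le1$, and let $\delta$ be small. There is a measure $\mu$, supported within $\delta$ of the support of $\nu$, with $[\mu]_\alpha\les1$ and $\|\mu\|\les\|\nu\|$, such that
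\begin{equation}\label{eq:slice}
\int(F_\delta\nu)^{q'+j}\less\|\nu\|+\delta^{-\beta}\iint\frac{\rho^{m-1-q'+\beta}\,w^{\alpha'(q'-1)-q'+\beta}}{V(P)}\,\varrho^\Gamma K^{q'-1}\,d\mu(\zeta)\,d\mu^j(P).
\end{equation}
Here $P=(\zeta_1,\dots,\zeta_j)$ is a tuple of spheres meeting in an $m$-sphere of radius $\rho$, $w=\dist(\zeta,\aff P)$, and
\[
K=\sup_{r\ge\delta}r^{-\alpha'}\mu\big(N_r(\aff(P,\zeta))\cap N_{Cw}(\aff P)\big).
\]
The integral is over a region where $\rho\gtrsim V(P,\zeta)=V(P)w$, and $\delta^{1/2}\les\varrho\les1$. If $j=1$, then $\rho\sim1$. If in addition $\nu$ has sufficiently small support, then $\varrho^2\gtrsim\Delta/d$ for the pair $(\zeta_1,\zeta)$.
\end{lemma}

\begin{proof}
Write $F=F_\delta\nu$. The spheres through a point $y$ form the graph $\zeta_{n+1}=2x\cdot y-|y|^2$, which has bounded slope. So for spheres with $|Q_\zeta(y)|\le\delta$, heights exceeding $\delta$ can be computed from the centers, up to constant factors. We compute heights, $w$ and $V$ from the centers in this proof.

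\emph{Step 1: choice of $P$.} Let $h_0=C_1\delta$ if $j=1$ and $h_0=C_1\delta^{1/2}$ otherwise, where $C_1$ is large. The set $\{F\le C_2\}$ contributes $O(\|\nu\|)$, so let $F(y)\ge C_2$, where $C_2$ is large in terms of $C_1$.

Sample $j+1$ spheres independently from the normalized restriction of $\nu$ to $\{|Q_\zeta(y)|\le\delta\}$. Let $h$ be the least height of the simplex of their centers. Then $h<h_0$ has probability $O(h_0^{\alpha-j+1}/(\delta F(y)))\le1/2$. Project $y$ to the affine span of the centers. One barycentric coordinate of the projection is at least $1/(j+1)$. So $y$ is at distance at least $h/(j+1)$ from the span of some $j$ of the centers.

By symmetry, with probability at least $1/(2j+2)$, the first $j$ spheres $P$ and the last sphere $\zeta$ satisfy
\begin{equation}\label{eq:good}
w\ge h_0,\qquad\rho\ge c\max(h_0,V(P)w),
\end{equation}
where $\rho$ is the distance from $y$ to the span of the centers of $P$. Shift the last coordinate of each $\zeta_i$ by $-Q_{\zeta_i}(y)$. This gives a tuple $\tilde P$ of spheres through $y$ with the same centers. They meet in an $m$-sphere of radius $\rho$.

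Let $F_{\tilde P}$ be $F_\delta$ of the restriction of $\nu$ to those $\zeta$ that satisfy \eqref{eq:good}. By Jensen's inequality,
\[
F(y)^{q'+j}\les\delta^{-j}\int_{\max_i|Q_{\zeta_i}(y)|\le\delta}F_{\tilde P}(y)^{q'}\,d\nu^j(P).
\]
Let $\tilde\nu$ be the average of the shifts of $\nu$ by at most $\delta$ in the last coordinate, and put $\mu=\nu+\tilde\nu$. The Jacobian of $(Q_{\zeta_1},\dots,Q_{\zeta_j})$ is $2^j\rho V(P)$. The coarea formula therefore gives
\begin{equation}\label{eq:coarea}
\int_{F\ge C_2}F^{q'+j}\les\int\frac{\rho^{m-1}}{V(P)}\int_{\Sp^m}F_P(c_P+\rho u)^{q'}\,du\,d\tilde\nu^j(P),
\end{equation}
where $c_P+\rho\Sp^m$ is the intersection of the spheres in $P$.

\emph{Step 2: the inner integral.} Fix $P$. We keep only those $\zeta$ whose annuli meet $c_P+\rho\Sp^m$, and we restrict $w$ to a dyadic range. Let $\Pi$ be the affine span of this $m$-sphere. For $c_P+y\in\Pi$ we have
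\[
(Q_\zeta-Q_{\zeta_1})(c_P+y)=-2w(e\cdot y-\rho\tau)
\]
for some $L_\zeta=(e,\tau)$ with $|e|=1$. Thus $|Q_\zeta(c_P+\rho u)|\le\delta$ implies $|L_\zeta(u)|\le\delta_1$, where $\delta_1\sim\delta/(\rho w)$. We have $\delta_1<1$, by \eqref{eq:good} if $j\ge2$ and because $\rho\sim1$ if $j=1$. In particular $|\tau|\le2$.

Suppose $|L_{\zeta'}-L_\zeta|\le a$, and let $w'\sim w$ be the height of $\zeta'$. On $\Pi$, the affine function
\[
(Q_{\zeta'}-Q_{\zeta_1})-(w'/w)(Q_\zeta-Q_{\zeta_1})
\]
agrees with one whose coefficients are $O(aw)$. The affine functions vanishing on $\Pi$ are spanned by the $Q_{\zeta_i}-Q_{\zeta_1}$. Hence $\zeta'$ lies within $O(aw)$ of $\aff(P,\zeta)$. Also $aw\gtrsim\delta$ when $a\ge\delta_1$.

So the maximal density in Lemma~\ref{lem:radii}, for the image of $\nu$ under $\zeta\mapsto L_\zeta$, is $O(w^{\alpha'}K)$. By that lemma, the inner integral in \eqref{eq:coarea} is
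\[
\less\int(\rho w)^{-q'}\delta_1^{-\beta}\varrho^\Gamma(w^{\alpha'}K)^{q'-1}\,d\nu(\zeta),\qquad\varrho^2=\max(|1-\tau^2|,\delta_1).
\]
This proves \eqref{eq:slice}. Finally, for $j=1$,
\[
1-\tau^2=\frac{\big((t+t_1)^2-w^2\big)\big(w^2-(t-t_1)^2\big)}{4t_1^2w^2},
\]
and $w\sim d$. This gives the last assertion.
\end{proof}

\subsection{Three model cases}

\begin{proposition}\label{prop:model}
The statement $\E(m,\alpha',2+\gamma,0)$ holds in the following cases.
\begin{enumerate}[label=(\Alph*)]
\item $m\ge4$, $0<\gamma\le1$, and $\alpha'=1+\frac\gamma{1+\gamma}$.
\item $m=3$, $0<\gamma\le\frac12$, and $\alpha'=1+\frac{2\gamma}{1+\gamma}$.
\item $m=3$, $\frac12<\gamma\le1$, and $\alpha'=2+\frac{2\gamma-1}{1+\gamma}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Normalize $[\nu]_{\alpha'}=1$. By the triangle inequality we may assume that $\nu$ has small support. In particular there are no external tangencies.

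(A) Write $\alpha'=1+\theta$, so that $\theta\le1/2$. We claim that three $\delta$-annuli meet in measure $O(\delta^3/V_\delta)$. Use polar coordinates about the first center. The radius lies in an interval of length $O(\delta)$. The other two annuli confine the projection of the angular variable to a certain $2$-plane to a rectangle of area $O(\delta^2/V_\delta)$. For $m\ge4$, the projection of surface measure on $\Sp^{m-1}$ to a $2$-plane has bounded density. This proves the claim.

Now \eqref{eq:simplex1} with $j=l=1$ gives $\E(m,\alpha',3,1-2\theta)$. By \eqref{eq:Elambda}, Theorem~\ref{thm:CHL} and H\"older's inequality,
\[
\|A_\lambda^*\nu\|_{2+\gamma}^{2+\gamma}\less\lambda^{-(1-\gamma)\theta+\gamma(1-2\theta)}\|\nu\|=\|\nu\|.
\]

(B) Write $\alpha'=1+\theta$, so that $\theta\le2/3$ and $\gamma=\theta/(2-\theta)$. By Section~\ref{sec:circles}, $\E(2,1,1+\gamma,0)$ holds. Apply Lemma~\ref{lem:slice} with $j=1$. In this case $\Gamma=-\gamma$, and $K$ is the function $\Lambda$ of Lemma~\ref{lem:lines} for $\mu$. By H\"older's inequality, the double integral in \eqref{eq:slice} is bounded by
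\[
\iint w^{-1}\varrho^{-\gamma}\Lambda^\gamma\le\Big(\iint w^{-1}\varrho^{-\theta}\Big)^{\frac1{2-\theta}}\Big(\iint w^{-1}\Lambda^{\frac\theta{1-\theta}}\Big)^{\frac{1-\theta}{2-\theta}}.
\]
Since $\varrho^2\gtrsim\max(\Delta/d,\delta)$, the first integral is $\less\|\nu\|$ by Lemma~\ref{lem:tangent}, with $b$ close to $\theta/2$. The second is $\less\|\nu\|$ by Lemma~\ref{lem:lines}.

(C) Write $\alpha'=2+\theta$, so that $\theta\le1/2$. In the plane, two $\delta$-annuli with nearby parameters meet in area $O(\delta^2(d+\delta)^{-1/2}(\Delta+\delta)^{-1/2})$; see \cite[Lemma 3.2]{Wolff99}. For $b<\theta$ this is $O(\delta^{2+b-1/2}d^{-1}(\Delta/d)^{-b})$. So Lemma~\ref{lem:tangent} gives $\E(2,1+2\theta,2,\frac12-\theta)$.

Apply Lemma~\ref{lem:slice} to this statement, with $j=1$. Here $\Gamma=0$, and the integrand is
\[
\les w^{\theta-1/2}K\les w^{-1}\sum_rr^{-1-2\theta}\mu(N_r(\aff(\zeta_1,\zeta))),
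\]
where $r$ is dyadic and $\delta\le r\les1$. By \eqref{eq:simplex2} with $j=1$ and $l=2$, we obtain $\E(3,\alpha',3,\frac12-\theta)$. As in (A),
\[
\|A_\lambda^*\nu\|_{2+\gamma}^{2+\gamma}\less\lambda^{-(1-\gamma)\frac{1+\theta}2+\gamma(\frac12-\theta)}\|\nu\|=\|\nu\|.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:annuli} for $n\ge3$}
Write $\alpha=k+\theta$, where $k$ is an integer and $0<\theta\le1$. Choose parameters from the following table.
\[
\renewcommand{\arraystretch}{1.6}
\begin{array}{|c|c|c|c|c|c|c|}
\hline
\text{case}&k&\theta_c&j&l&m=n-j&\gamma\\
\hline\hline
\text{(A)}&\le n-3&\frac1{k+1}&k-1&2&\ge4&\frac{k\theta}{1-\theta}\\
\hline
\text{(B)}&n-2&\frac2{2n-3}&n-3&2&3&\frac{k\theta}{2-\theta}\\
\hline
\text{(C)}&n-1&\frac1{n-1}&n-3&3&3&\frac{1+(n-2)\theta}{2-\theta}\\
\hline
\end{array}
\]
The exponent $q$ conjugate to $p(n,n-\alpha)$ equals $j+2+\gamma$, with $\gamma$ evaluated at $\min(\theta,\theta_c)$. By monotonicity in $\alpha$, we may assume $\theta\le\theta_c$. Then $\gamma$ lies in the range of the corresponding case of Proposition~\ref{prop:model}. Let $\alpha'$ be as in that case, and let $\omega=l-1+(j+1)\theta$. A direct check in each row gives
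\begin{equation}\label{eq:identity}
\alpha=j+l-1+\theta,\qquad(j+1)\theta\le1,\qquad\alpha'(1+\gamma)=\omega+(l-1+\theta)\gamma.
\end{equation}
If $j=0$, then $\alpha=\alpha'$ and we are done.

Let $j\ge1$ and $[\nu]_\alpha=1$, and apply Lemma~\ref{lem:slice} with $q'=2+\gamma$ and $\beta=0$. Since $(2-\alpha')(1+\gamma)\le1$, we have $\Gamma\ge0$. Since $\alpha'\ge1$, the exponent of $w$ is at least $-1$. Thus the integrand in \eqref{eq:slice} is
\[
\les V(P,\zeta)^{-1}\rho^{m-3-\gamma}K^{1+\gamma}\les V(P,\zeta)^{-\omega_0}K^{1+\gamma}.
\]
Here $\omega_0=1$ in case (A). In cases (B) and (C) we take $\omega_0=1+\gamma$ and use $\rho\gtrsim V(P,\zeta)$. In every case $\omega_0<\omega$.

The $r$-neighborhood of a $j$-plane has $\mu$-measure $O(r^{l-1+\theta})$. By \eqref{eq:identity},
\[
K^{1+\gamma}\les\sum_rr^{-\omega}\mu(N_r(\aff(P,\zeta))),
\]
where $r$ is dyadic and $\delta\le r\les1$. Now \eqref{eq:simplex2} gives $\int(F_\delta\nu)^q\less\|\nu\|$. \qed

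\section{Lower bounds}\label{sec:lower}

We prove Theorem~\ref{thm:main}(ii) with the examples of \cite[Section 5.4]{CDK}. Let $i=\lceil s\rceil$ and write $\R^n=\R^{n-i}\times\R^i$. Take $T=\{0\}\times C$, where $C\subset\R^i$ is a product of self-similar Cantor sets or intervals with $|N_r(C)|\sim r^{i-s}$. Then $T$ satisfies \eqref{eq:cover}. Suppose $\ST$ is bounded on $L^p$.

First let $E=B^{n-i}(0,C_1\delta)\times B^i(0,C_1\delta^{1/2})$. Consider the spheres with center $(x',x'')$ and radius $|x'|$, where $1\le|x'|\le2$ and $|x''|\le\delta^{1/2}$. They meet $E$ in surface measure $\gtrsim\delta^{n-1-i/2}$. So $\ST1_E\gtrsim\delta^{n-1-i/2}$ on a set of measure $\gtrsim\delta^{(i-s)/2}$. Since $|E|\sim\delta^{n-i/2}$, we get
\begin{equation}\label{eq:low1}
(p-1)(n-1-i/2)\ge1-(i-s)/2.
\end{equation}

Next let $i\ge2$, and let $E$ be the $C_1\delta$-neighborhood of $\{0\}\times\Sp^{i-1}$. Use the spheres with $1\le|x'|\le2$, $|x''|\le\delta$ and radius $(1+|x'|^2)^{1/2}$. Then $\ST1_E\gtrsim\delta^{n-i}$ on a set of measure $\gtrsim\delta^{i-s}$. Since $|E|\sim\delta^{n-i+1}$, we get
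\begin{equation}\label{eq:low2}
(p-1)(n-i)\ge1-(i-s).
\end{equation}

A set satisfying \eqref{eq:cover} for $\lfloor s\rfloor$ also satisfies it for $s$. Use \eqref{eq:low1} when $s\le2$ and \eqref{eq:low2} when $s\ge2$, in each case for both $s$ and $\lfloor s\rfloor$. This gives the two terms in the definition of $p(n,s)$. \qed

\appendix
\section{Geometric estimates for fractal measures}\label{sec:app}

\subsection{A high--low estimate}
For a measure $\mu$ on $\R^d$ and a hyperplane $H$, put
\[
M_r(H)=r^{-1}\int(1+\dist(\zeta,H)/r)^{-2}\,d\mu(\zeta).
\]
Hyperplanes $\{\zeta\cdot e=\tau\}$ carry the measure $de\,d\tau$.

\begin{lemma}\label{lem:HL}
There is a constant $C_0$ such that for all $K\ge1$ and $r>0$,
\[
\int_{M_r\ge C_0M_{Kr}}M_r^2\les_Kr^{-1}\|\mu\|\sup_\zeta\mu(B(\zeta,r)).
\]
\end{lemma}

\begin{proof}
Replace $(1+|\tau|)^{-2}$ by a comparable function with compact Fourier support, such as a sum of two shifted Fej\'er kernels. Split $M_r$ smoothly at frequency $1/(Kr)$ in the variable $\tau$. The low part is $O(M_{Kr})$, with a constant independent of $K$. So for large $C_0$ the high part dominates on the domain of integration. By Plancherel's theorem and polar coordinates, the integral of its square is
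\[
\les_Kr^{d-1}\int_{|\xi|\les1/r}|\widehat\mu(\xi)|^2d\xi\les r^{-1}\|\mu\|\sup_\zeta\mu(B(\zeta,r)).\qedhere
\]
\end{proof}

\subsection{Simplices}

\begin{proof}[Proof of Lemma~\ref{lem:simplex}]
Let $\alpha=j+l-1+\theta$. Let $\pi$ be an $l\times d$ matrix with independent standard Gaussian entries, and define
\[
R_a(\pi,u)=a^{-l}\int e^{-|u-\pi\zeta|^2/a^2}d\nu(\zeta),\qquad I(a)=\mathbb E\int_{\R^l}R_a^{j+2}\,du.
\]
For each tuple $Z=(\zeta_0,\dots,\zeta_{j+1})$, a Gaussian computation gives
\begin{equation}\label{eq:gauss}
\mathbb E\int\prod_ia^{-l}e^{-|u-\pi\zeta_i|^2/a^2}\,du\sim V_a(Z)^{-l}.
\end{equation}
Hence $I(a)\sim\int V_a^{-l}d\nu^{j+2}$. We compare $I(a)$ with $I(b)$, where $b=a^{1-\eps}$.

First consider the set where $a^lR_a\ge C_1b^{\alpha-j}$. The $b$-neighborhood of a $j$-plane has measure $O(b^{\alpha-j})$. So if $C_1$ is large, at least half of $R_a^{j+2}$ comes from tuples all of whose heights exceed $b$. For these $V_a\sim V_b$. By \eqref{eq:gauss}, this set contributes $O(I(b))$.

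On the complementary set, split $R_a=R^{\rm lo}+R^{\rm hi}$ smoothly at frequency $1/b$ in $u$. The low part is the convolution of $R_b$ with a kernel of bounded $L^1$ norm. So the points where it dominates contribute $O(I(b))$. For $|\xi|\gtrsim1/b$ we have
\[
\mathbb E|\widehat\nu(\pi^{\top}\xi)|^2=\iint e^{-|\xi|^2|\zeta-\zeta'|^2/2}\,d\nu\,d\nu\les b^\alpha\|\nu\|.
\]
Thus $\mathbb E\|R^{\rm hi}\|_2^2\les a^{-l}b^\alpha\|\nu\|$. The points where the high part dominates therefore contribute
\[
\les(a^{-l}b^{\alpha-j})^j\,a^{-l}b^\alpha\|\nu\|\les a^{\omega-l-O(\eps)}\|\nu\|.
\]

Let $\tau<\infty$ be the infimum of the exponents for which $I(a)\les a^{-\tau}\|\nu\|$ uniformly in $\nu$. We have shown that $\tau\le\max((1-\eps)\tau,\ l-\omega+O(\eps))$ for every small $\eps$. Since $l-\omega\ge0$, this forces $\tau\le l-\omega$, which is \eqref{eq:simplex1}.

Now let $\omega_0\le\omega_1<\omega$. On the tuples with $d_{j+1}\sim a$ we have $V\sim V_a\les a$, and so $V^{-\omega_1}\les a^{l-\omega_1}V_a^{-l}$. Degenerate tuples form a null set, because $\alpha>j$. Summing over dyadic $a$ gives
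\[
\int V^{-\omega_1}d\nu^{j+2}\les\|\nu\|.
\]
Since $V(Z,\zeta)=V(Z)\dist(\zeta,\aff Z)$, the left side of \eqref{eq:simplex2} is $O(r^{\omega_1}\|\nu\|)$. Take $\omega_1$ close to $\omega$.
\end{proof}

\subsection{Pairs}
In both proofs below we may restrict to pairs at distance $\sim1$. Indeed, the pairs at distance $\sim w$ lie in boundedly overlapping balls $B$ of radius $O(w)$. Dilate $B$ to unit size and multiply $\nu$ by $w^{-\alpha}$, where $\alpha>1$ is the dimension in the hypothesis. The case $w\sim1$ then bounds the contribution of $B$ by $w^{\alpha-1}\nu(B)$, and this can be summed. In Lemma~\ref{lem:lines}, the function $\Lambda$ gains a further factor $w^\theta\les1$.

\begin{proof}[Proof of Lemma~\ref{lem:tangent}]
Embedding $\R^2$ in $\R^3$, we may assume $n=3$. It suffices to show that for small $\delta$,
\[
\nu^2\{d\sim1,\ \Delta\le\delta\}\less\delta^{(\alpha-1)/2}\|\nu\|.
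\]
On this set $|t-t'|\sim1$. By symmetry, its measure is
\[
\les\delta\iint\chi(t-t')\,\phi_\delta*\sigma_{t-t'}(x-x')\,d\nu\,d\nu,
\]
where $\chi\in C_c^\infty(0,\infty)$ is nonnegative and $\phi_\delta$ is as in Section~\ref{sec:reduce}. In $\R^3$ we have $\widehat{\sigma_t}(\xi)=\sin(t|\xi|)/(t|\xi|)$. Write $\chi(t)/t=\int e^{i\tau t}h(\tau)\,d\tau$ with $h$ Schwartz. The last expression is then
\[
\les\delta\sum_\pm\int|h(\tau)|\int_{|\xi|\les1/\delta}|\widehat\nu(\xi,\tau\pm|\xi|)|^2\,\frac{d\xi}{|\xi|}\,d\tau.
\]
Apply Theorem~\ref{thm:CHL} with $g=e^{-i\tau t}$, after a translation in $t$. The frequencies $|\xi|\sim\lambda$ contribute $\less\delta\lambda^{1-(\alpha-1)/2}\|\nu\|$, and $|\xi|\le1$ contributes $O(\delta\|\nu\|)$. Now sum over $\lambda\les1/\delta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lines}]
For a pair with $w\sim1$, let $\ell$ be the line through it and let $\Lambda_r=r^{-1}\nu(N_r(\ell))\les r^{\theta-1}$. Fix a small $\eta>0$ and choose a dyadic $r\ge\delta$ maximizing $r^\eta\Lambda_r$. Pairs with $r\gtrsim1$ have $\Lambda\les\delta^{-\eta}$. The others have $\Lambda\les\delta^{-\eta}r^{\theta-1}$. So it suffices to show that, for each small $r$, the pairs choosing $r$ have measure $O_\eta(r^\theta\|\nu\|)$.

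The hyperplanes passing within $r$ of both points form a set of measure $\sim r^2$. On this set $M_r\gtrsim\Lambda_r$, where $M_r$ is defined using $\nu$. The average of $M_{Kr}$ over this set is
\[
\les\int\frac{d\nu(\zeta)}{\dist(\zeta,\ell)+Kr}\les\sum_{r'\ge Kr}\Lambda_{r'}\les_\eta K^{-\eta}\Lambda_r,
\]
where $r'$ is dyadic. If $K=K(\eta)$ is a large power of $2$, then $M_r\ge C_0M_{Kr}$ for at least half of these hyperplanes. By Fubini's theorem and Lemma~\ref{lem:HL},
\[
r^2\,\nu^2\{\text{pairs choosing }r\}\les\int_{M_r\ge C_0M_{Kr}}(rM_r)^2\les r^{2+\theta}\|\nu\|.\qedhere
\]
\end{proof}

\end{document}
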